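\documentclass[11pt,a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}{Conjecture}
\renewcommand{\theconj}{\Alph{conj}}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{nt}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\av}{\mathbf{a}}
\newcommand{\bv}{\mathbf{b}}
\newcommand{\cv}{\mathbf{c}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\fv}{\mathbf{f}}
\newcommand{\g}{\mathbf{g}}
\newcommand{\h}{\mathbf{h}}
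\newcommand{\ig}{\mathbf{i}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\lm}{lm}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[$F$-polynomials and $\g$-vectors from the Laurent phenomenon]{Sign-coherence from the Laurent phenomenon.\\ Applications to $F$-polynomials and $\g$-vectors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Demonet proved six conjectures of Fomin and Zelevinsky on $F$-polynomials and $\g$-vectors for the skew-symmetrizable matrices that come from a non-degenerate group species with potential. We give a short elementary proof that works for every skew-symmetrizable matrix. The main point is that the sign-coherence of $\cv$-vectors follows from the Laurent phenomenon: one expands an initial cluster variable in a mutated cluster and sets the coefficients to zero. We use no representation theory, no scattering diagrams and no positivity theorem.
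\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The purpose of this note is to prove the main result of Demonet's paper \cite{Dem} by elementary means, and without its hypothesis on the exchange matrix. That result consists of six conjectures of Fomin and Zelevinsky \cite{FZ4}, which are stated below. We take only two facts about cluster algebras from the literature: the Laurent phenomenon, and the separation formula that accompanies the definition of $F$-polynomials and $\g$-vectors. Both were known when the conjectures were made.

For skew-symmetric matrices, the conjectures were first proved by Derksen, Weyman and Zelevinsky \cite{DWZ}, using representations of quivers with potentials. Plamondon \cite{Pla} and Nagao \cite{Nag} found other categorical approaches. Demonet extended the method of \cite{DWZ} to the matrices realized by a non-degenerate locally free group species with potential, and showed that some skew-symmetrizable matrices have no such realization. His formula for $F$-polynomials and $\g$-vectors in terms of decorated representations is neither used nor reproved here.

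Nakanishi and Zelevinsky \cite{NZ} reduced the first five conjectures to the sign-coherence of $\cv$-vectors. Gross, Hacking, Keel and Kontsevich \cite{GHKK} then settled the general case by constructing cluster scattering diagrams and proving their invariance under mutation. See also Li and Pan \cite{LP} for an approach to $F$-polynomials through a recursive construction of Newton polytopes. Burcroff and Neville \cite{BN} observed in May 2026 that the known proofs of sign-coherence all depend on substantial machinery.

Here is our argument in outline. As long as sign-coherence holds along a sequence of mutations, two things remain true: the cluster variables become Laurent monomials when the principal coefficients $y$ are set to $0$, and the $\cv$-vectors are dual to the $\g$-vectors. This much is in \cite{FZ4} and \cite{NZ}. Suppose now that the $k$-th $\cv$-vector of the seed we have reached has entries of both signs. Then the $k$-th exchange binomial vanishes at $y=0$. By the Laurent phenomenon, negative powers of the $k$-th cluster variable always come multiplied by this binomial, so they disappear at $y=0$. Applied to the \emph{initial} cluster variables, this says that the $k$-th row of the inverse of the matrix of $\g$-vectors is nonnegative. By duality the $k$-th $\cv$-vector is nonnegative, which is a contradiction.

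This step, carried out in section \ref{sec:sign}, is the new one; we know of no earlier occurrence of it. Section \ref{sec:seeds} fixes the notation. In section \ref{sec:axis} we restrict the $F$-polynomials to a coordinate axis, and in section \ref{sec:monomials} we compare cluster monomials by an argument adapted from Cao \cite{Cao}. The conjectures are deduced in section \ref{sec:appl}, and section \ref{sec:ex} contains two computations in rank two.

Let $I$ be a finite set and $B=(b_{ij})_{i,j\in I}$ a skew-symmetrizable integer matrix. For $j\in I$ and a finite sequence $\ig$ of elements of $I$, let $F^B_{j;\ig}$ and $\g^B_{j;\ig}$ be the $F$-polynomial and the $\g$-vector of the $j$-th cluster variable obtained by mutating along $\ig$. We write $[a]_+=\max(a,0)$.

\begin{conj}[{\cite[conjecture 5.4]{FZ4}}]\label{cA}
The value of $F^B_{j;\ig}$ at the origin is $1$.
\end{conj}

\begin{conj}[{\cite[conjecture 5.5]{FZ4}}]\label{cB}
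One of the monomials of $F^B_{j;\ig}$ is divisible by all the others, and its coefficient is $1$.
\end{conj}

\begin{conj}[{\cite[conjecture 7.12]{FZ4}}]\label{cC}
Let $k\ig$ be the sequence $\ig$ preceded by $k\in I$. The vectors $\g=\g^B_{j;\ig}$ and $\g'=\g^{\mu_k(B)}_{j;k\ig}$ are related by
\[
g'_k=-g_k,\qquad g'_i=g_i+[b_{ik}]_+g_k-b_{ik}\min(g_k,0)\quad(i\neq k).
\]
\end{conj}

(In \cite{Dem}, the last $b_{ik}$ is misprinted as $b_{jk}$.)

\begin{conj}[{\cite[conjecture 6.13]{FZ4}}]\label{cD}
Given $\ig$ and $k$, the $k$-th coordinates of the vectors $\g^B_{j;\ig}$, $j\in I$, are all nonnegative or all nonpositive.
\end{conj}

\begin{conj}[{\cite[conjecture 7.10(2)]{FZ4}}]\label{cE}
Given $\ig$, the family $(\g^B_{j;\ig})_{j\in I}$ is a basis of the lattice $\Z^I$.
\end{conj}

\begin{conj}[{\cite[conjecture 7.10(1)]{FZ4}}]\label{cF}
Suppose that $\av,\av'\in\N^I$ satisfy $\sum_j a_j\g^B_{j;\ig}=\sum_j a'_j\g^B_{j;\ig'}$. Then some permutation $\sigma$ of $I$ has the following properties: $a_j=a'_{\sigma(j)}$ for all $j$, and
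\[
\g^B_{j;\ig}=\g^B_{\sigma(j);\ig'},\qquad F^B_{j;\ig}=F^B_{\sigma(j);\ig'}\qquad\text{whenever } a_j\neq0.
\]
In particular, the $\g$-vector of a cluster variable determines its $F$-polynomial.
\end{conj}

\begin{mainthm}
Conjectures \ref{cA}--\ref{cF} hold for every skew-symmetrizable integer matrix $B$.
\end{mainthm}

As in \cite{Dem}, one obtains the linear independence of cluster monomials when $B$ has full rank (corollary \ref{cor:indep}).

\section{Seeds and Laurent expansions}\label{sec:seeds}

\begin{nt}
The standard basis of $\Z^I$ is $(\e_i)_{i\in I}$. We apply $[\,\cdot\,]_+$ to vectors entrywise, and we write $z^{\av}=\prod_i z_i^{a_i}$ for a family $z=(z_i)_{i\in I}$. We denote by $\T$ the tree with edges labelled by $I$ in which each vertex meets exactly one edge of each label.
\end{nt}

\begin{df}
Let $\Fc$ be a field of rational functions over $\Q$ in $2|I|$ variables, and let $y=(y_i)_{i\in I}$ be a family in $\Fc$. A \emph{pattern} assigns to each $t\in\T$ the following data:
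\begin{itemize}
\item a \emph{cluster} $x_t=(x_{j;t})_{j\in I}$, which together with $y$ freely generates $\Fc$;
\item a skew-symmetrizable integer matrix $B_t=(b_{ij;t})$, with columns $\bv_{j;t}$;
\item an integer $I\times I$ matrix $C_t$, with columns $\cv_{j;t}$.
\end{itemize}
If an edge labelled $k$ joins $t$ to $t'$, we require the usual mutation rules. Omit the index $t$ from the matrix entries and columns, and use a prime for those at $t'$. Then $b'_{ij}=-b_{ij}$ if $k\in\{i,j\}$, and $\cv'_k=-\cv_k$. For $i,j\neq k$,
\begin{align*}
b'_{ij}&=b_{ij}+[b_{kj}]_+[b_{ik}]_+-[-b_{kj}]_+[-b_{ik}]_+,\\
\cv'_j&=\cv_j+[b_{kj}]_+[\cv_k]_+-[-b_{kj}]_+[-\cv_k]_+.
\end{align*}
Finally, $x_{j;t'}=x_{j;t}$ for $j\neq k$, and
\[
x_{k;t}\,x_{k;t'}=P_{k;t},\qquad\text{where}\quad
P_{k;t}=y^{[\cv_k]_+}x_t^{[\bv_k]_+}+y^{[-\cv_k]_+}x_t^{[-\bv_k]_+}.
\]
\end{df}

Positive integers $d_i$ such that $d_ib_{ij;t}=-d_jb_{ji;t}$ at one vertex $t$ have this property at every vertex, and we fix such integers. In particular $b_{kk;t}=0$, so $P_{k;t}$ does not involve $x_{k;t}$. We put
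\[
L_t=\Z[y]\bigl[x_{j;t}^{\pm1}:j\in I\bigr],\qquad \hat y_{j;t}=y^{\cv_{j;t}}x_t^{\bv_{j;t}}.
\]

The first result that we quote is the Laurent phenomenon, in its standard form with polynomial coefficients.

\begin{thm}[{\cite[theorem 3.1]{FZ1}, \cite[proposition 11.2]{FZ2}}]\label{thm:laurent}
In any pattern, every cluster variable belongs to $L_t$ for every $t\in\T$.
\end{thm}

\begin{df}[{\cite[\S 3, \S 6]{FZ4}}]
Fix $t_0\in\T$. The \emph{principal pattern} of $B$ is the one with $B_{t_0}=B$ and $C_{t_0}$ the identity matrix. We write $x=x_{t_0}$ and $\hat y=\hat y_{t_0}$. Each of its cluster variables has a unique expression
\begin{equation}\label{eq:def}
x_{j;t}=x^{\g_{j;t}}F_{j;t}(\hat y),\qquad \g_{j;t}\in\Z^I,\quad F_{j;t}\in\Z[Y_i:i\in I].
\end{equation}
Thus $F_{j;t}(y)$ is obtained from $x_{j;t}$ by setting every $x_i$ equal to $1$. If the edges labelled by $\ig$ lead from $t_0$ to $t$, then $\g^B_{j;\ig}=\g_{j;t}$ and $F^B_{j;\ig}=F_{j;t}$. The matrix with columns $\g_{j;t}$ is denoted by $G_t$.
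\end{df}

The second quoted result is the separation formula, which extends \eqref{eq:def} to arbitrary coefficients.

\begin{thm}[{\cite[corollary 6.3]{FZ4}}]\label{thm:sep}
In any pattern, suppose that the edges labelled by $\ig$ lead from $s$ to $t$. Then, for each $j$, there is a Laurent monomial $p$ in $y$ such that
\[
x_{j;t}=p\;x_s^{\g}\,F(\hat y_s),\qquad\text{where } \g=\g^{B_s}_{j;\ig}\text{ and } F=F^{B_s}_{j;\ig}.
\]
\end{thm}

From now on we work in the principal pattern of $B$. We shall use the following familiar consequence of theorem \ref{thm:laurent} (compare \cite[\S 4]{BFZ}).

\begin{lem}\label{lem:div}
Let $t\in\T$, $k\in I$ and $\Lambda=\Z[y][x_{j;t}^{\pm1}:j\neq k]$. Write a cluster variable $z$ as $\sum_m z_m\,x_{k;t}^m$ with $z_m\in\Lambda$. Then $P_{k;t}$ divides $z_m$ in $\Lambda$ for every $m<0$.
\end{lem}

\begin{proof}
Let $t'$ be the neighbour of $t$ along the edge $k$. Then $z=\sum_m z_mP_{k;t}^m\,x_{k;t'}^{-m}$. Since $z\in L_{t'}=\Lambda[x_{k;t'}^{\pm1}]$ and $x_{k;t'}$ is transcendental over the fraction field of $\Lambda$, each $z_mP_{k;t}^m$ lies in $\Lambda$.
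\end{proof}

\section{Sign-coherence of $\cv$-vectors}\label{sec:sign}

\begin{nt}
Let $\Oc\subset\Fc$ be the localization of $\Q(x)[y]$ at the ideal generated by the $y_i$, and let $\pi:\Oc\to\Q(x)$ be the evaluation at $y=0$. By \eqref{eq:def}, the cluster variables lie in $\Oc$ and
\begin{equation}\label{eq:pi}
\pi(x_{j;t})=F_{j;t}(0)\,x^{\g_{j;t}}.
\end{equation}
For $\mathbf u,\mathbf v\in\Z^I$, put $\langle\mathbf u,\mathbf v\rangle=\sum_i d_iu_iv_i$.
\end{nt}

\begin{thm}\label{thm:sign}
The following statements hold at every $t\in\T$:
\begin{enumerate}
\item[(a)] $F_{j;t}(0)=1$ for all $j$;
\item[(b)] $\langle\cv_{i;t},\g_{j;t}\rangle=d_i\delta_{ij}$ for all $i,j$;
\item[(c)] for each $k$, the entries of $\cv_{k;t}$ are all nonnegative or all nonpositive.
\end{enumerate}
\end{thm}

\begin{proof}
Statements (a) and (b) are clear at $t_0$. Assume that they hold at $t$. We prove (c) at $t$, and then (a) and (b) at each neighbour of $t$.

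By (a) and \eqref{eq:pi}, the $x_{j;t}$ are units of $\Oc$. Hence
\begin{equation}\label{eq:mono}
L_t\subset\Oc\qquad\text{and}\qquad\pi(x_t^{\h})=x^{G_t\h}\quad(\h\in\Z^I).
\end{equation}
Taking determinants in (b) gives $\det C_t\cdot\det G_t=1$, so
\begin{equation}\label{eq:unimod}
C_t,\,G_t\in\mathrm{GL}(\Z^I).
\end{equation}
In particular, no $\cv_{k;t}$ is zero.

\smallskip
\emph{Step 1: statement \textup{(c)} at $t$.} Suppose that $\cv=\cv_{k;t}$ has both a positive entry and a negative entry, and choose $i$ with $c_i<0$. Each of the two terms of $P_{k;t}$ contains one of the variables $y$, so $\pi(P_{k;t})=0$. Expand the initial variable $x_i$ as in lemma \ref{lem:div}:
\[
x_i=\sum_m z_m\,x_{k;t}^m.
\]
The lemma gives $\pi(z_m)=0$ for $m<0$. By \eqref{eq:mono}, $x_i=\pi(x_i)$ is therefore a linear combination of monomials $x^{G_t\h}$ with $h_k\geq0$. So $\e_i=G_t\h$ for some such $\h$, and (b) yields
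\[
d_ic_i=\langle\cv,\e_i\rangle=\langle\cv,G_t\h\rangle=d_kh_k\geq0.
\]
This contradicts $c_i<0$.

\smallskip
\emph{Step 2: statements \textup{(a)} and \textup{(b)} at a neighbour.} Let an edge labelled $k$ join $t$ to $t'$. As before, we omit the index $t$ and use primes at $t'$. By step 1, there is a sign $\eps$ such that $\eps\cv_k\in\N^I\setminus\{0\}$. The mutation rules become
\begin{gather}
x_{k;t}\,x_{k;t'}=x_t^{[-\eps\bv_k]_+}+y^{\eps\cv_k}\,x_t^{[\eps\bv_k]_+},\label{eq:exch}\\
\cv'_k=-\cv_k,\qquad \cv'_j=\cv_j+[\eps b_{kj}]_+\cv_k\quad(j\neq k).\label{eq:c}
\end{gather}
Apply $\pi$ to \eqref{eq:exch}. The last term vanishes, so \eqref{eq:pi} shows that $F_{k;t'}(0)=1$ and
\begin{equation}\label{eq:g}
\g'_k=-\g_k+\sum_{j\neq k}[-\eps b_{jk}]_+\,\g_j.
\end{equation}
The other cluster variables are unchanged, so (a) holds at $t'$.

For $j\neq k$ we have $\langle\cv_k,\g_j\rangle=0$, whence $\langle\cv'_i,\g'_j\rangle=d_i\delta_{ij}$ for all $i$. Moreover $\langle\cv'_k,\g'_k\rangle=d_k$, and for $i\neq k$,
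\[
\langle\cv'_i,\g'_k\rangle=d_i[-\eps b_{ik}]_+-d_k[\eps b_{ki}]_+=0.
\]
So (b) holds at $t'$.
\end{proof}

Formulas \eqref{eq:mono}--\eqref{eq:g} are now available at every vertex.

\begin{rem}
Step 2 is not new: see \cite[proposition 5.6]{FZ4} and \cite[theorem 1.2 and proposition 1.3]{NZ}, where sign-coherence is a hypothesis. The degeneration $y\to0$ also plays a central role in \cite{GHKK}. Step 1 shows that the duality (b) and the Laurent phenomenon together supply the hypothesis needed for the next mutation.
\end{rem}

\section{$F$-polynomials along a coordinate axis}\label{sec:axis}

\begin{nt}
Fix $k\in I$. Let $\gamma_{j;t}$ be the $k$-th coordinate of $\g_{j;t}$. Let $f_{j;t}\in\Z[Y_k]$ be obtained from $F_{j;t}$ by setting $Y_i=0$ for all $i\neq k$.
\end{nt}

The next proposition takes the place of the identity $h_k=\min(0,g_k)$ used in \cite{DWZ} and \cite{Dem}. The two cases in its proof are those of \cite[\S 3]{NZ}.

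\begin{prop}\label{prop:axis}
For every $t\in\T$, the integers $\gamma_{j;t}$, $j\in I$, are all nonnegative or all nonpositive, and
\[
f_{j;t}=(1+Y_k)^{[-\gamma_{j;t}]_+}.
\]
\end{prop}

\begin{proof}
We first note that $f_{j;t}=1$ implies $\gamma_{j;t}\geq0$. Indeed, if $f_{j;t}=1$, then setting $y_i=0$ for $i\neq k$ turns $x_{j;t}$ into the monomial $x^{\g_{j;t}}$. This specialization does not change the binomial $P_{k;t_0}$. If $\gamma_{j;t}$ were negative, lemma \ref{lem:div} at $t_0$ would make this binomial divide a Laurent monomial, which is impossible.

It follows that the proposition holds at $t$ if and only if
\begin{equation}\label{eq:delta}
\text{there is $\delta\in\{0,1\}$ such that } f_{j;t}=(1+Y_k)^{-\delta\gamma_{j;t}}\text{ for all } j.
\end{equation}
For if \eqref{eq:delta} holds with $\delta=0$, then all $\gamma_{j;t}\geq0$ by the previous paragraph. If it holds with $\delta=1$, then all $\gamma_{j;t}\leq0$ because the $f_{j;t}$ are polynomials. The converse is clear.

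The proposition is true at $t_0$. Assume it at $t$, let an edge labelled $\ell$ join $t$ to $t'$, and let $\eps$ be the sign of $\cv_\ell=\cv_{\ell;t}$. Specializing \eqref{eq:exch} gives
\[
f_\ell f'_\ell=\prod_{j\neq\ell}f_j^{[-\eps b_{j\ell}]_+}+\nu\prod_{j\neq\ell}f_j^{[\eps b_{j\ell}]_+},
\]
where $\nu$ is obtained from $Y^{\eps\cv_\ell}$ by setting $Y_i=0$ for $i\neq k$.

If $\cv_\ell\notin\Z\e_k$, then $\nu=0$. Comparing with \eqref{eq:g}, we see that \eqref{eq:delta} holds at $t'$ with the same $\delta$ as at $t$.

If $\cv_\ell\in\Z\e_k$, then $\eps\cv_\ell=\e_k$ by \eqref{eq:unimod}, and $\nu=Y_k$. For $j\neq\ell$, theorem \ref{thm:sign}(b) gives $\gamma_j=0$, and so $f_j=1$. Hence $\gamma_\ell=\pm1$ by \eqref{eq:unimod}, $\gamma'_\ell=-\gamma_\ell$ by \eqref{eq:g}, and $f_\ell f'_\ell=1+Y_k$. From $f_\ell=(1+Y_k)^{[-\gamma_\ell]_+}$ we get $f'_\ell=(1+Y_k)^{[-\gamma'_\ell]_+}$. Since $\gamma'_\ell$ is the only nonzero $\gamma'_j$, the proposition holds at $t'$.
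\end{proof}

\section{Cluster monomials}\label{sec:monomials}

A \emph{cluster monomial} is an element $x_t^{\av}$ with $\av\in\N^I$, and its $\g$-vector is $G_t\av$. Let $M_t$ be the group of Laurent monomials in $x_t$ and $y$. The following lemma is a case of Cao's monomial avoidance property \cite[\S 2]{Cao}. We include a proof, in which monomial orders replace his tropical points.

\begin{lem}\label{lem:avoid}
Let $u=x_t^{\av}$ and $u'=x_{t'}^{\av'}$ be cluster monomials. If $u$ has a nonzero coefficient when $u'$ is written as a linear combination of elements of $M_t$, then $u\in\Z u'$.
\end{lem}

\begin{proof}
Choose a total order on $M_{t'}$ compatible with multiplication. The leading monomial of a Laurent polynomial is multiplicative, so it extends to a group homomorphism $\lm:\Fc^\times\to M_{t'}$. If finitely many elements have distinct leading monomials, the largest of these is the leading monomial of their sum.

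We claim that $\lm$ is injective on $M_s$ for every $s\in\T$. This is clear for $s=t'$. Assume it for $s$, and let an edge labelled $k$ join $s$ to $s'$. The two terms of $P_{k;s}$ are distinct elements of $M_s$, because $\cv_{k;s}\neq0$. So one of them, say $m$, satisfies $\lm(P_{k;s})=\lm(m)$. As $m$ does not involve $x_{k;s}$, the substitution $x_{k;s'}\mapsto m/x_{k;s}$ is an isomorphism $M_{s'}\to M_s$. It preserves $\lm$, which proves the claim.

Thus the terms of the expansion of $u'$ at $t$ have distinct leading monomials, and so $u'=\lm(u')\geq\lm(u)$. In other words, every monomial in the expansion of $u$ at $t'$ is at most $u'$. The same argument for the reverse order shows that each is at least $u'$. Hence $u\in\Z u'$.
\end{proof}

\begin{prop}\label{prop:inj}
Two cluster monomials with the same $\g$-vector are equal.
\end{prop}

\begin{proof}
Let $u=x_t^{\av}$ and $u'=x_{t'}^{\av'}$, with $G_t\av=G_{t'}\av'$. Write $u'=\sum_{\h}q_{\h}(y)\,x_t^{\h}$ with $q_{\h}\in\Z[y]$. Applying $\pi$ gives
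\[
x^{G_t\av}=\sum_{\h}q_{\h}(0)\,x^{G_t\h}.
\]
Since $G_t$ is injective, $q_{\av}(0)=1$. Lemma \ref{lem:avoid} gives $u\in\Z u'$, and the scalar is $1$ because $\pi(u)=\pi(u')\neq0$.
\end{proof}

\section{Applications to the conjectures}\label{sec:appl}

We now prove the Main Theorem. The matrix $B$ was arbitrary, so the results above also apply to $-B$ and to $\mu_k(B)$.

\begin{prop}
Conjectures \ref{cA}, \ref{cD} and \ref{cE} hold.
\end{prop}

\begin{proof}
They are, respectively, theorem \ref{thm:sign}(a), the first assertion of proposition \ref{prop:axis}, and \eqref{eq:unimod}.
\end{proof}

\begin{prop}
Conjecture \ref{cB} holds.
\end{prop}

\begin{proof}
We argue as in \cite[\S 5]{FZ4}. Replacing every $(B_t,C_t)$ by $(-B_t,-C_t)$ gives a pattern with the same clusters, in which each $\hat y_{i;t}$ is inverted. Apply theorem \ref{thm:sep} to this pattern with $s=t_0$, and set every $x_i$ equal to $1$. We obtain
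\[
F^B_{j;\ig}(y)=y^{\fv}\,F^{-B}_{j;\ig}(y^{-1})\qquad\text{for some }\fv\in\Z^I.
\]
Now $F^{-B}_{j;\ig}$ is a polynomial with constant term $1$. So $y^{\fv}$ has coefficient $1$ in $F^B_{j;\ig}(y)$, and is divisible by all its other monomials.
\end{proof}

\begin{prop}
Conjecture \ref{cC} holds.
\end{prop}

\begin{proof}
Let $t_1$ be the neighbour of $t_0$ along the edge $k$. Put $x'=x_{t_1}$, $\hat y'=\hat y_{t_1}$, $F=F^B_{j;\ig}$ and $F'=F^{\mu_k(B)}_{j;k\ig}$. With $\bv_k$ the $k$-th column of $B$, we have
\[
x'_k=x_k^{-1}x^{[-\bv_k]_+}(1+\hat y_k),\qquad \hat y'_k=\hat y_k^{-1}.
\]
For $i\neq k$, $\hat y'_i$ is the product of $y_i$ and an element of $\Q(x,y_k)$, by \eqref{eq:c}. Theorem \ref{thm:sep} with $s=t_1$ gives
\[
x^{\g}F(\hat y)=p\;(x')^{\g'}F'(\hat y')
\]
for a Laurent monomial $p$ in $y$.

Regard $F(\hat y)$ and $F'(\hat y')$ as polynomials in the $y_i$, $i\neq k$, over $\Q(x,y_k)$. Proposition \ref{prop:axis} gives their constant terms, which are nonzero. So $p$ is a power of $y_k$, and
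\[
x^{\g}(1+\hat y_k)^{[-g_k]_+}=p\;(x')^{\g'}(1+\hat y_k^{-1})^{[-g'_k]_+}.
\]
Expand both sides as Laurent series in $y_k$ over $\Q(x)$ and compare the lowest terms. Since $\hat y_k=y_kx^{\bv_k}$, we find
\[
\g=\g'-2g'_k\e_k+g'_k[-\bv_k]_+-[-g'_k]_+\bv_k.
\]
The $k$-th coordinate gives $g'_k=-g_k$. The others then give
\[
g'_i=g_i+[-b_{ik}]_+g_k+b_{ik}[g_k]_+=g_i+[b_{ik}]_+g_k-b_{ik}\min(g_k,0).\qedhere
\]
\end{proof}

\begin{prop}
Conjecture \ref{cF} holds.
\end{prop}

\begin{proof}
Let $\ig$ and $\ig'$ lead from $t_0$ to $t$ and $t'$, and let $J$ and $J'$ be the supports of $\av$ and $\av'$. By proposition \ref{prop:inj}, $x_t^{\av}=x_{t'}^{\av'}$.

For $j\in J'$, the variable $x_{j;t'}$ is therefore a unit of $L_t$, so it equals $\pm x_t^{\h_j}$ for some $\h_j\in\Z^I$. Applying $\pi$ shows that the sign is $+$. No $P_{k;t}$ is a unit of $L_t$, so $\h_j\in\N^I$ by lemma \ref{lem:div}. As $\sum_{j\in J'}a'_j\h_j=\av$, each $\h_j$ is supported in $J$.

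Thus the $x_{j;t'}$, $j\in J'$, lie in the monoid generated by the $x_{j;t}$, $j\in J$. By symmetry, the two families generate the same monoid. Both generate it freely, and a free commutative monoid has only one basis. So there is a bijection $\sigma:J\to J'$ with $x_{j;t}=x_{\sigma(j);t'}$, and then $a_j=a'_{\sigma(j)}$. Extend $\sigma$ to any permutation of $I$. Equal cluster variables have the same $\g$-vector and the same $F$-polynomial by \eqref{eq:def}, so $\sigma$ has the required properties. The last assertion is the case where $\av$ and $\av'$ are standard basis vectors.
\end{proof}

This completes the proof of the Main Theorem. For completeness we add the consequence pointed out in \cite[remark 7.11]{FZ4}.

\begin{cor}\label{cor:indep}
If $B$ has full rank, the cluster monomials of any cluster algebra with exchange matrix $B$ are linearly independent over its coefficient ring.
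\end{cor}

\begin{proof}
Over any coefficient semifield $\mathbb P$, the separation formula \cite[corollary 6.3]{FZ4} writes a cluster monomial as $x^{\g}F(\hat y)/F|_{\mathbb P}(y)$, where $F$ is the corresponding product of $F$-polynomials and $F|_{\mathbb P}(y)\in\mathbb P$. By conjecture \ref{cF}, distinct cluster monomials have distinct $\g$. Choose a linear form $\lambda$ that is positive on every column of $B$. By conjecture \ref{cA}, the coefficient of $x^{\g}$ in the cluster monomial is a unit, and every other exponent of $x$ has a larger value of $\lambda$. In a nontrivial linear relation, the term $x^{\g}$ with $\lambda(\g)$ minimal could not cancel.
\end{proof}

\section{An example and a counterexample}\label{sec:ex}

Take $B=\left(\begin{smallmatrix}0&1\\-2&0\end{smallmatrix}\right)$, so that $(d_1,d_2)=(2,1)$. The table gives the $\cv$-vectors after each mutation, and the $\g$-vector and $F$-polynomial of the new cluster variable.
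\[
\begin{array}{l|c|c|c|l}
\ig&\cv_1&\cv_2&\g&F\\ \hline
(1)&(-1,0)&(1,1)&(-1,2)&1+Y_1\\
(1,2)&(1,2)&(-1,-1)&(-1,1)&1+Y_1+Y_1Y_2\\
(1,2,1)&(-1,-2)&(0,1)&(-1,0)&1+Y_1+2Y_1Y_2+Y_1Y_2^2\\
(1,2,1,2)&(-1,0)&(0,-1)&(0,-1)&1+Y_2
\end{array}
\]
For $k=2$, the first three mutations fall under the first case in the proof of proposition \ref{prop:axis}. The fourth is made at the $\cv$-vector $\e_2$, and there the factor $1+Y_2$ appears on the axis.

The duality of theorem \ref{thm:sign}(b) does not imply sign-coherence by itself. Apply \eqref{eq:c} and \eqref{eq:g} to the non-integer matrix $\left(\begin{smallmatrix}0&1/2\\-1/2&0\end{smallmatrix}\right)$, with $d_1=d_2=1$, along $\ig=(1,2)$. Both mutations are made at nonnegative $\cv$-vectors, and the result is
\[
\cv_1=(-\tfrac34,\tfrac12),\quad\cv_2=(-\tfrac12,-1),\qquad
\g_1=(-1,\tfrac12),\quad\g_2=(-\tfrac12,-\tfrac34).
\]
These are dual bases, yet $\cv_1$ has entries of both signs. What is missing for this matrix is the Laurent phenomenon, on which step 1 rests.

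\end{document}
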